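\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\Dst}{\Delta^\star}

\title{Additive Two Approximation for Directed Minimum Degree Spanning Tree: Almost-Linear Time and $\NC$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the minimum degree spanning tree problem in \emph{directed} graphs. Given a digraph with $n$ nodes, $m$ arcs and a root, we seek a spanning tree directed towards the root whose maximum in-degree is close to the optimum $\Dst$.

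The best published guarantee is $\Dst+2$, obtained by iterated rounding of linear programs [Bansal, Khandekar and Nagarajan'2009]. Known combinatorial algorithms lose a nearly logarithmic additive term, and the recent fast algorithms for undirected graphs do not apply.

We give a deterministic algorithm that reaches $\Dst+2$ in $m^{1+o(1)}$ time. A variant reaches $\lceil(1+\epsilon)(\Dst+1)\rceil+1$ in $\tilde O(m/\epsilon)$ time. The algorithm also runs in $\NC$. For undirected graphs, a refinement gives the optimal guarantee $\Dst+1$ in $\NC$, even for Steiner trees.

Our approach uses no local search. It reduces the problem to one \emph{depth-first search} followed by bipartite matching.
\end{abstract}

\section{Introduction}\label{sec:intro}

In the \emph{directed minimum degree spanning tree} problem, we receive a digraph $G=(V,E)$ with $n$ nodes and $m$ arcs, and a root $r$ that every node can reach. A \emph{spanning in-tree} picks one outgoing arc at each node other than $r$, so that following the picked arcs always leads to $r$. We want an in-tree whose maximum in-degree is as small as possible, and we write $\Dst$ for this optimum. The case $\Dst=1$ is a directed Hamiltonian path, so the problem is NP-hard. With individual degree bounds it also contains the undirected problem, by orienting each edge both ways.

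For undirected graphs, F\"urer and Raghavachari~\cite{FR94} reach degree $\Dst+1$ in $\tilde O(mn)$ time.\footnote{The notation $\tilde O(\cdot)$ suppresses factors polylogarithmic in $n$. For an undirected graph, $\Dst$ is the optimal maximum degree.} Bhattacharya, Farokhnejad and Wang~\cite{BFW26} recently improved the time to $\tilde O(mn^{3/4})$. With Saranurak~\cite{BFSW26}, they then obtained $\tilde O(mn^{2/3})$ time, and also degree $\lceil(1+\epsilon)\Dst\rceil+1$ in $\tilde O(m/\epsilon^2)$ time. The latter paper lists arborescences among the degree-constrained problems for which fast algorithms are far less developed.

Indeed, the best published guarantee for digraphs is $\Dst+2$, due to Bansal, Khandekar and Nagarajan~\cite{BKN09}. Their algorithm repeatedly computes extreme points of a linear program. Among combinatorial algorithms, the best guarantee is $(1+\epsilon)\Dst+O(\log n/\log\log n)$, in polynomial time for constant $\epsilon$, due to Duan and Zhang~\cite{DZ17}. We know of no almost-linear time algorithm with even a constant ratio. Our main result matches the guarantee of~\cite{BKN09} in almost-linear time.

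\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given a digraph $G$ and a root $r$, returns a spanning in-tree of maximum in-degree at most $\Dst+2$ in $m^{1+o(1)}$ time. It also has a purely combinatorial implementation that runs in $\tilde O(m\sqrt n)$ time.
\end{theorem}

The factor $m^{o(1)}$ comes only from maximum flow. It can be traded for a small multiplicative error.

\begin{theorem}\label{thm:near}
For every $\epsilon\in(0,1]$, there is a deterministic combinatorial algorithm that returns a spanning in-tree of maximum in-degree at most $\lceil(1+\epsilon)(\Dst+1)\rceil+1$ in $\tilde O(m/\epsilon)$ time.
\end{theorem}

The parallel version of the problem goes back to~\cite{FR90}, which gives an $O(\log n)$ ratio for directed and undirected graphs. We know of no published parallel algorithm with constant additive error in either case. Recall that $\NC$ means deterministic polylogarithmic depth with polynomially many processors.

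\begin{theorem}\label{thm:nc}
The following can be computed in $\NC$.
\begin{enumerate}
\item[(a)] In a digraph, a spanning in-tree of maximum in-degree at most $\Dst+2$.
\item[(b)] In a connected undirected graph, a spanning tree of maximum degree at most $\Dst+1$. More generally, for a given set of terminals, a Steiner tree whose maximum degree is within one of optimal.
\end{enumerate}
\end{theorem}

Part (b) is best possible unless $\mathsf P=\mathsf{NP}$. Both parts are reductions to bipartite matching, which was recently placed in $\NC$~\cite{CGGRT26}. Appendix~\ref{app:matching} shows that some use of matching is unavoidable.

\paragraph{Remark.}
All three theorems hold when each node $v$ has its own degree bound $b(v)$. For instance, the algorithm of Theorem~\ref{thm:main} either returns an in-tree with in-degrees at most $b(v)+2$, or correctly reports that the bounds $b$ cannot be met. We prove the results in this form. We do \emph{not} obtain additive error one in digraphs, and Section~\ref{sec:overview-undirected} explains where the second unit is lost.

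\paragraph{Other Related Work.}
Krishnan and Raghavachari~\cite{KR01} obtained in-degree $O(\Dst+\log n)$ by local search in quasi-polynomial time, and~\cite{DZ17} made this polynomial. Our lower bound on $\Dst$ (Observation~\ref{obs:adm}) is of the kind used in these papers, and it is a directed counterpart of Win's toughness condition~\cite{Win89}. For undirected graphs, further fast algorithms appear in~\cite{DHZ20,CQT21}, distributed ones in~\cite{DHIN19}, and the minimum cost version is settled in~\cite{SL07}.

Several of our ingredients are classical. The loops of a depth-first search are due to Tarjan~\cite{Tar76}. Covering the subtrees of a depth-first search tree by back edges is central to the biconnectivity algorithms of Khuller and Vishkin~\cite{KV94}. Choosing the outgoing arcs of components by a matching is the idea of~\cite{FR90}. To our knowledge, the new step is the observation that \emph{all} loops, at all levels of nesting, can be served by a single matching with one extra unit of capacity per node.

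\section{Notations and Preliminaries}\label{sec:prelim}

An arc $(u,v)$ has \textbf{tail} $u$ and \textbf{head} $v$. It \textbf{leaves} a set $X\subseteq V$ if $u\in X$ and $v\notin X$. We write $N(X)$ for the set of heads of the arcs that leave $X$. A set $S\subseteq V$ \textbf{traps} $X$ if $N(X)\subseteq S$; the sets $S$ and $X$ may intersect. For a function $c$ on $V$, we write $c(S)=\sum_{v\in S}c(v)$. We assume $n\ge2$ and discard the arcs whose tail is $r$.

\paragraph{Degree Bounds.}
We are given bounds $b:V\to\{0,\dots,n\}$. They are \textbf{feasible} if some spanning in-tree has in-degree at most $b(v)$ at every node $v$. They are \textbf{admissible} if no set $S$ traps more than $b(S)$ pairwise disjoint nonempty subsets of $V-\{r\}$. Appendix~\ref{app:unknown} explains how to choose $b$ when $\Dst$ is unknown.

\begin{observation}\label{obs:adm}
Feasible bounds are admissible.
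\end{observation}

\begin{proof}
Let $T^\star$ be an in-tree that meets the bounds, and let $S$ trap disjoint nonempty sets $X_1,\dots,X_k\subseteq V-\{r\}$. Some arc of $T^\star$ leaves each $X_i$, and its head is in $S$. These $k$ arcs have distinct tails, so $k\le b(S)$.
\end{proof}

\paragraph{Tools.} We use the following results as black boxes.

\begin{fact}\label{fact:flow}
Consider a network with $M$ arcs and polynomially bounded integer capacities. An integral maximum flow can be found deterministically in $M^{1+o(1)}$ time~\cite{BCK23}. A phase of Dinic's algorithm takes $\tilde O(M)$ time~\cite{ST83}. Unless the flow is already maximum, a phase increases both the flow value and the residual distance from the source to the sink.
\end{fact}

\begin{fact}\label{fact:nc}
A maximum weight perfect matching in a bipartite graph with polynomially bounded weights can be found in $\NC$~\cite{CGGRT26}. Constructing a depth-first search tree from a given node, in an undirected or a directed graph, reduces in $\NC$ to this problem~\cite{AA88,AAK90} (see also~\cite{FGT16}). Hence it is in $\NC$ too.
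\end{fact}

In particular, maximum bipartite matching with node capacities is in $\NC$: copy each node according to its capacity, and pad the graph with dummy nodes and edges of weight zero.

\subsection{Basic Building Blocks: Loops}\label{sec:loops}

Run a depth-first search on $G-r$, following arcs from tail to head, and let $D$ be the resulting forest. The arcs of $D$ point from parents to children, so \emph{every node has in-degree at most one in $D$}. Let $D_h$ be the set of descendants of $h$ in $D$, including $h$.

\begin{definition}
For $h\in V-\{r\}$, the \textbf{loop} $K_h$ is the node set of the strongly connected component of $G[D_h]$ that contains $h$. We call $h$ its \textbf{header}.
\end{definition}

There are exactly $n-1$ loops, and some of them are singletons.

\begin{lemma}\label{lem:loops}
The loops have the following properties.
\begin{enumerate}
\item Any two loops are disjoint or nested. If $K_g\subsetneq K_h$, then $h\notin K_g$.
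\item Every node of $K_h$ can be reached from $h$ along arcs of $D$.
\item If $Y\subseteq V-\{r\}$ is nonempty and $G[Y]$ is strongly connected, then $Y\subseteq K_h$ for some $h\in Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $K_g$ and $K_h$ intersect, then so do $D_g$ and $D_h$, say with $D_g\subseteq D_h$. Now $K_g\cup K_h$ is a strongly connected subset of $D_h$, so $K_g\subseteq K_h$. If the inclusion is strict, then $g$ is a proper descendant of $h$, and so $h\notin D_g$.

The second property holds because $K_h\subseteq D_h$.

For the third, let $h$ be the first node of $Y$ that the search discovers. At that moment, every other node of $Y$ can be reached from $h$ through undiscovered nodes, so it becomes a descendant of $h$. Thus $Y\subseteq D_h$, and hence $Y\subseteq K_h$.
\end{proof}

We represent the loops by the \textbf{loop tree} $L$, which has node set $V$ and root $r$. The parent of $h$ is the header of the smallest loop that strictly contains $K_h$, or $r$ if there is none. Thus $K_h$ is the set of descendants of $h$ in $L$.

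\begin{fact}[\cite{Tar76,BGK08}]\label{fact:looptree}
Given $G$ and $D$, the loop tree can be computed deterministically in $\tilde O(m)$ time.
\end{fact}

To apply Facts~\ref{fact:nc} and~\ref{fact:looptree} to a forest, add a temporary start node with an arc to every node of $G-r$.

\section{Technical Overview}\label{sec:overview}

\subsection{The Obstacle in Digraphs}

The algorithms of~\cite{FR94,BFW26,BFSW26} detach a subtree and attach it again through some node $w$ inside it. In an undirected graph, only $w$ and its new neighbor gain an edge. In a digraph, the root of the subtree must first get to $w$ along a directed path, and \emph{every} node on this path gains a child. Paths from different steps can pile up on the same nodes.

The contraction approach of~\cite{FR90} has a related weakness. Each round uses a matching to choose an outgoing arc for every current component. A round may add about $\Dst$ to the in-degree of a node, and there are $\Theta(\log n)$ rounds.

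\subsection{Our Key Insights}

\paragraph{All paths can share one forest.}
We route every such path along $D$. Since $D$ has in-degree one, all paths together cost one unit per node, however deeply they are nested. By Lemma~\ref{lem:loops}, the only sets in which a walk can then get stuck are the loops. So it suffices to choose one arc leaving each loop, without overloading any head.

\paragraph{All rounds can share one matching.}
At first sight, choosing a separate arc for each loop is far too wasteful. The optimal tree may leave a long chain of nested loops with a single arc. However, suppose that $S$ traps two nested loops. The outer loop is strongly connected, so some arc goes from the inner loop to the rest of the outer one. The head of this arc lies in $S$. Thus each additional level of nesting reveals a new node of $S$, and that node can pay for the level. Hall's condition therefore holds with capacities $b(v)+1$.

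\subsection{Saving One Unit in Undirected Graphs}\label{sec:overview-undirected}

In an undirected graph, the loops are just the subtrees of the search tree, and every edge leaving a subtree goes to an ancestor. So the capacity inside a subtree is wanted only by smaller subtrees within it. We can then decide bottom-up which subtrees need an arc of their own, and the extra unit in Hall's condition disappears. In a digraph, cross arcs let outside loops compete for the capacity inside a loop. This is why we lose the second unit there.

\section{Loop Covers}\label{sec:covers}

\begin{definition}
A \textbf{loop cover} is a set $C\subseteq E$ that contains an arc leaving each loop.
\end{definition}

\begin{lemma}\label{lem:cover}
If $C$ is a loop cover, then every node can reach $r$ in the digraph $H=(V,\,E(D)\cup C)$.
\end{lemma}

\begin{proof}
Suppose that the set $X$ of nodes that cannot reach $r$ in $H$ is nonempty. No arc of $H$ leaves $X$. Let $Y$ be a strongly connected component of $H[X]$ that is a sink among these components. Then no arc of $H$ leaves $Y$.

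By Lemma~\ref{lem:loops}(3), we have $Y\subseteq K_h$ for some $h\in Y$. By Lemma~\ref{lem:loops}(2), all of $K_h$ can be reached from $h$ in $H$, so $K_h\subseteq Y$. Hence $Y=K_h$. But $C$ contains an arc leaving $K_h$, which is a contradiction.
\end{proof}

\begin{definition}
Let $c:V\to\mathbb Z_{\ge0}$. A \textbf{$c$-assignment} gives each loop $K$ an arc that leaves $K$, so that at most $c(v)$ loops receive an arc with head $v$. We say that such a loop is \textbf{assigned to} $v$. In a \textbf{partial} $c$-assignment, some loops may receive no arc.
\end{definition}

\begin{corollary}\label{cor:tree}
A $c$-assignment can be turned into a spanning in-tree with in-degree at most $c(v)+1$ at every node $v$. This takes $O(n)$ time, and it can also be done in $\NC$.
\end{corollary}

\begin{proof}
The assigned arcs form a loop cover $C$. The digraph $H$ of Lemma~\ref{lem:cover} has $O(n)$ arcs, and each node $v$ has in-degree at most $c(v)+1$ in it. Return an in-tree of shortest paths to $r$ in $H$.
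\end{proof}

\section{Our Algorithm}\label{sec:algorithm}

The algorithm rests on two lemmas, which we prove in Sections~\ref{sec:key} and~\ref{sec:compute}. The first says that an assignment exists, and the second says that we can find one quickly.

\begin{lemma}\label{lem:key}
If $b$ is admissible, then every set $S\subseteq V$ traps at most $b(S)+|S|$ loops. Consequently, a $(b+1)$-assignment exists.
\end{lemma}

\begin{lemma}\label{lem:compute}
There are deterministic algorithms for the following tasks.
\begin{enumerate}
\item Find a $(b+1)$-assignment or report that none exists. This can be done in $m^{1+o(1)}$ time, in $\tilde O(m\sqrt n)$ time using Dinic's algorithm, and in $\NC$.
\item Given $\epsilon\in(0,1]$, find a $c_\epsilon$-assignment for $c_\epsilon(v):=\lceil(1+\epsilon)(b(v)+1)\rceil$, or correctly report that $b$ is not admissible. This takes $\tilde O(m/\epsilon)$ time using Dinic's algorithm.
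\end{enumerate}
\end{lemma}

\subsection{Description of Our Algorithm}

\begin{enumerate}
\item Compute a depth-first search forest $D$ of $G-r$, and its loops.
\item Call Lemma~\ref{lem:compute}. If it returns no assignment, report that $b$ is infeasible.
\item Return a spanning in-tree that uses only the arcs of $D$ and the assigned arcs.
\end{enumerate}

\subsection{Analysis of Our Algorithm: Proofs of Theorems~\ref{thm:main}, \ref{thm:near} and~\ref{thm:nc}(a)}

If $b$ is feasible, then it is admissible by Observation~\ref{obs:adm}. By Lemma~\ref{lem:key}, Step~2 then returns an assignment. So a report of infeasibility is always correct.

Whenever Step~2 succeeds, Corollary~\ref{cor:tree} gives a spanning in-tree. Its in-degrees are at most $b(v)+2$ if we use Lemma~\ref{lem:compute}(1), and at most $c_\epsilon(v)+1$ if we use Lemma~\ref{lem:compute}(2).

Steps~1 and~3 take $\tilde O(m)$ time, so Step~2 dominates the running time. In parallel, we obtain $D$ from Fact~\ref{fact:nc}, and each loop $K_h$ from the transitive closure of $G[D_h]$. Hence all three steps are in $\NC$. With the search over uniform bounds in Appendix~\ref{app:unknown}, the three statements follow. \qed

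\medskip
The argument used only admissibility. It therefore also proves a directed analogue of Win's theorem.

\begin{corollary}
If no set $S$ traps more than $b(S)$ disjoint nonempty subsets of $V-\{r\}$, then $G$ has a spanning in-tree with in-degree at most $b(v)+2$ at every node $v$.
\end{corollary}

\section{Key Property of the Loops: Proof of Lemma~\ref{lem:key}}\label{sec:key}

Fix $S\subseteq V$, and call a loop \textbf{trapped} if $S$ traps it. A trapped loop is \textbf{minimal} if it strictly contains no other trapped loop. By Lemma~\ref{lem:loops}(1), the minimal trapped loops are pairwise disjoint. They avoid $r$, so admissibility bounds their number by $b(S)$. The next claim handles the others.

\begin{claim}\label{cl:private}
For every trapped loop $K$ that is not minimal, there is a node $v\in S$ such that $K$ is the smallest trapped loop containing $v$.
\end{claim}

\begin{proof}
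Let $U$ be the union of the trapped loops strictly contained in $K$. This set is nonempty, and by Lemma~\ref{lem:loops}(1) it misses the header of $K$. Since $G[K]$ is strongly connected, there is an arc $(u,v)$ with $u\in U$ and $v\in K-U$.

The node $u$ lies in a trapped loop $K'\subseteq U$. The arc $(u,v)$ leaves $K'$, so $v\in S$. Finally, $v$ lies in $K$, and it lies in no smaller trapped loop because $v\notin U$.
\end{proof}

The node $v$ in Claim~\ref{cl:private} determines $K$. So at most $|S|$ trapped loops are not minimal, and $S$ traps at most $b(S)+|S|$ loops in total.

Now let $\mathcal K$ be any family of loops, and let $S=\bigcup_{K\in\mathcal K}N(K)$. Then $S$ traps every member of $\mathcal K$, so
\[
|\mathcal K|\;\le\;\sum_{v\in S}\bigl(b(v)+1\bigr).
\]
This is Hall's condition for the bipartite graph that joins each loop $K$ to the nodes of $N(K)$, where node $v$ has capacity $b(v)+1$. Hence a $(b+1)$-assignment exists. \qed

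\section{Computing an Assignment: Proof of Lemma~\ref{lem:compute}}\label{sec:compute}

In $\NC$, we write down the bipartite graph of Section~\ref{sec:key} and apply Fact~\ref{fact:nc}. This graph can have $\Theta(n^2)$ edges even when $G$ is sparse, so the sequential algorithms need a compact version of it.

\subsection{A Sparse Flow Network}

In this subsection, depths and ancestors refer to the loop tree $L$, and $r$ has depth zero. For an arc $(u,v)$, let $\ell(u,v)$ be the depth of $u$ minus the depth of the lowest common ancestor of $u$ and $v$. The arc leaves $K_h$ exactly when $h$ is an ancestor of $u$ but not of $v$. Equivalently, $h$ is among the first $\ell(u,v)$ nodes on the path from $u$ to the root of $L$.

Given capacities $c$, we build a network $\mathcal N_c$. It has a source $s$, a sink $t$, and a copy of each node $v\in V$. It also has a node $[x,i]$ whenever $i\ge0$ and $x$ has depth at least $2^i$. This node stands for the first $2^i$ nodes on the path from $x$ to the root. The arcs are as follows.
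\begin{itemize}
\item For each $h\ne r$, there is an arc $s\to[h,0]$ of capacity one.
\item For each node $[x,i]$ with $i\ge1$, there are arcs $[x,i-1]\to[x,i]$ and $[x',i-1]\to[x,i]$ of capacity $n$. Here $x'$ is the ancestor $2^{i-1}$ levels above $x$.
\item For each $(u,v)\in E$ with $\ell:=\ell(u,v)\ge1$, there are arcs $[u,i]\to v$ and $[u',i]\to v$ of capacity $n$, both labeled $(u,v)$. Here $i=\lfloor\log_2\ell\rfloor$, and $u'$ is the ancestor $\ell-2^i$ levels above $u$.
\item For each $v\in V$, there is an arc $v\to t$ of capacity $c(v)$.
\end{itemize}

The network is acyclic, it has $O(m+n\log n)$ arcs, and all its paths have length $O(\log n)$. We can build it in $\tilde O(m)$ time from a table of the ancestors at distances $1,2,4,\dots$ of each node.

By induction on $i$, the node $[h,0]$ reaches $[x,i]$ exactly when $h$ is one of the nodes for which $[x,i]$ stands. So $[h,0]$ reaches an arc labeled $(u,v)$ exactly when $(u,v)$ leaves $K_h$. It follows that the integral flows of value $k$ correspond to the partial $c$-assignments that serve $k$ loops. We recover an assignment from a flow in $\tilde O(m)$ time by tracing each unit from $s$ to $t$.

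Applying the maximum flow algorithm of Fact~\ref{fact:flow} to $\mathcal N_{b+1}$ now gives the $m^{1+o(1)}$ bound.

\subsection{Short Augmenting Paths}

Fix an integral flow in $\mathcal N_c$, a decomposition of it into paths, and the corresponding partial assignment. A node $v$ is \textbf{full} if $c(v)$ loops are assigned to it. An \textbf{augmenting path of length $q$} is a sequence $K^1,v_1,\dots,K^q,v_q$ in which
\begin{itemize}
\item $K^1$ is unassigned and $v_q$ is not full,
\item $v_j\in N(K^j)$ for all $j$, and
\item $K^{j+1}$ is assigned to $v_j$ for all $j<q$.
\end{itemize}

\begin{observation}\label{obs:short}
If there is an augmenting path of length $q$, then the residual distance from $s$ to $t$ in $\mathcal N_c$ is $O(q\log n)$.
\end{observation}

\begin{proof}
The flow has value at most $n-1$, so no arc of capacity $n$ is saturated. Hence we can go from $K^j$ to $v_j$ along $O(\log n)$ residual arcs. We go from $v_j$ to $K^{j+1}$ by following the flow path of $K^{j+1}$ backwards. The first arc out of $s$ and the last arc into $t$ are unsaturated by definition.
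\end{proof}

\paragraph{The $\tilde O(m\sqrt n)$ Bound.}
We follow the argument of Hopcroft and Karp~\cite{HK73}. Suppose that the flow is $g>0$ units short of the maximum. Comparing the current assignment with a maximum one gives $g$ augmenting paths that share no loop. One of them has length at most $n/g$.

Each phase of Dinic's algorithm increases the residual distance. So, by Observation~\ref{obs:short}, we have $g\le\sqrt n$ after $O(\sqrt n\log n)$ phases. At most $\sqrt n$ further phases are needed. This completes the proof of Lemma~\ref{lem:compute}(1).

\paragraph{The $\tilde O(m/\epsilon)$ Bound.}
Here the spare capacity forces a short augmenting path.

\begin{claim}\label{cl:expand}
If $b$ is admissible, then every partial $c_\epsilon$-assignment that misses a loop has an augmenting path of length $O(\epsilon^{-1}\log n)$.
\end{claim}

\begin{proof}
Write $w(S)=b(S)+|S|$. Take an unassigned loop $K$ and let $S_1=N(K)$. This set is nonempty, since every node reaches $r$. Obtain $S_{j+1}$ from $S_j$ by adding $N(K')$ for every loop $K'$ assigned to a node of $S_j$. If $S_j$ contains a node that is not full, then there is an augmenting path of length at most $j$.

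Otherwise, at least $(1+\epsilon)\,w(S_j)$ loops are assigned to nodes of $S_j$. All of them are trapped by $S_{j+1}$, so Lemma~\ref{lem:key} gives
\[
w(S_{j+1})\;\ge\;(1+\epsilon)\,w(S_j).
\]
Since $1\le w(S_j)\le n^2+n$, this can happen only for $O(\epsilon^{-1}\log n)$ consecutive values of $j$.
\end{proof}

We run $\Theta(\epsilon^{-1}\log^2n)$ phases of Dinic's algorithm on $\mathcal N_{c_\epsilon}$, with a sufficiently large constant. If $b$ is admissible, then Claim~\ref{cl:expand} and Observation~\ref{obs:short} show that every loop is now assigned. So if some loop is still unassigned, we may report that $b$ is not admissible. This proves Lemma~\ref{lem:compute}(2). \qed

\section{Additive One in Undirected Graphs: Proof of Theorem~\ref{thm:nc}(b)}\label{sec:undirected}

In this section, $G$ is undirected and connected, $Q\subseteq V$ is a nonempty set of terminals, and $b(v)\ge1$ for all $v$. We call $b$ feasible if some tree in $G$ contains $Q$ and has degree at most $b(v)$ at each of its nodes $v$. Spanning trees are the case $Q=V$.

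Pick $r\in Q$, and let $D$ be a depth-first search tree of $G$ rooted at $r$. We write $N(D_h)$ for the set of nodes outside $D_h$ that have a neighbor in $D_h$. We will repeatedly use the standard fact that
\begin{equation}\label{eq:anc}
\text{every node of }N(D_h)\text{ is a proper ancestor of }h.
\end{equation}
Set $c(r)=b(r)$, and $c(v)=b(v)-1$ for $v\ne r$. If a tree meets the bounds $b$ and is oriented towards $r$, then each node $v$ has in-degree at most $c(v)$.

\subsection{Clients}

A node $h\ne r$ is \textbf{relevant} if $D_h$ contains a terminal. A set $X$ of nodes \textbf{fits in} a set $U\subseteq V$ if each $x\in X$ can be assigned to a node of $N(D_x)\cap U$, so that each node $v$ is used at most $c(v)$ times. The empty set always fits. We say that $x$ is \textbf{below} $h$ if it is a proper descendant of $h$.

\begin{definition}
We define \textbf{clients} from the leaves upwards. A node $h$ is a client if it is relevant and the set of clients below $h$ fits in $D_h$.
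\end{definition}

The algorithm computes the clients and tests whether they fit in $V$. The next three lemmas justify this.

\begin{lemma}\label{lem:u-sound}
Given an assignment showing that the clients fit in $V$, we can compute in $\NC$ a tree that contains $Q$ and has degree at most $b(v)+1$ at each of its nodes $v$.
\end{lemma}

\begin{proof}
For each client $x$, choose an edge from $D_x$ to the node assigned to $x$, and direct it towards that node. We claim that a chosen arc leaves $D_h$ for every relevant $h$. This is clear if $h$ is a client. Otherwise, the clients below $h$ do not fit in $D_h$. One of them is therefore assigned to a node outside $D_h$, and its arc leaves $D_h$.

Let $H$ consist of the chosen arcs and the edges of $D$, the latter directed away from $r$. From a relevant node $h$, we can walk down $D$ and then follow a chosen arc out of $D_h$. By~\eqref{eq:anc}, we arrive at a proper ancestor of $h$, which is relevant or equal to $r$. By induction on depth, every relevant node reaches $r$ in $H$. In particular, every terminal does.

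Take an in-tree of shortest paths to $r$ in $H$, on the nodes that reach $r$, and forget the directions. A node $v\ne r$ has at most $c(v)+1$ incoming arcs and one outgoing arc, so its degree is at most $b(v)+1$. The degree of $r$ is at most $c(r)=b(r)$.
\end{proof}

\begin{lemma}\label{lem:u-complete}
If $b$ is feasible, then the clients fit in $V$.
\end{lemma}

\begin{proof}
Write $\Gamma(X)=\bigcup_{x\in X}N(D_x)$. If the clients do not fit, then Hall's theorem gives a set $X$ of clients with $|X|>c(\Gamma(X))$. Choose such an $X$ that is minimal under inclusion.

Suppose that for some $h\in X$, the set $X'$ of members of $X$ below $h$ is nonempty. Since $h$ is a client, $X'$ fits in $D_h$, and so $|X'|\le c(\Gamma(X)\cap D_h)$. No member of $X-X'$ is below $h$, so~\eqref{eq:anc} gives $\Gamma(X-X')\subseteq\Gamma(X)-D_h$. Therefore
\[
|X-X'|\;>\;c(\Gamma(X))-c(\Gamma(X)\cap D_h)\;\ge\;c(\Gamma(X-X')),
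\]
which contradicts the minimality of $X$.

Hence the sets $D_x$ with $x\in X$ are pairwise disjoint. Each contains a terminal and avoids $r$. Take a tree that contains $Q$ and meets the bounds $b$, and orient it towards $r$. It has an arc leaving each of these sets. These arcs are distinct and have their heads in $\Gamma(X)$. So $|X|\le c(\Gamma(X))$, a contradiction.
\end{proof}

\subsection{Finding the Clients in Parallel}

\begin{lemma}\label{lem:u-nc}
Given $D$, the set of clients can be computed in $\NC$.
\end{lemma}

\begin{proof}
We use heavy paths~\cite{ST83}. Each non-leaf node marks a child with a largest subtree as heavy, and its other children as light. The edges to heavy children split $D$ into vertical paths, some of which may be single nodes. Every node has at most $\log_2n$ light ancestors.

We process these paths in $O(\log n)$ stages, in decreasing order of the number of light ancestors. The paths of one stage are handled simultaneously. Consider a path $p_1,\dots,p_k$, listed from the bottom. The clients in the subtrees of its light children are already known. For $0\le i<j\le k$, let $X_{i,j}$ consist of the clients in the subtrees of the light children of $p_{i+1},\dots,p_j$, together with $p_i$ if $i\ge1$.

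Suppose that $i=0$ or $p_i$ is a client, and that none of $p_{i+1},\dots,p_{j-1}$ is a client. We claim that the clients below $p_j$ fit in $D_{p_j}$ if and only if $X_{i,j}$ does. For $i=0$, the two sets are equal. For $i\ge1$, they differ by the clients below $p_i$. These fit in $D_{p_i}$, because $p_i$ is a client. By~\eqref{eq:anc}, no member of $X_{i,j}$ can be assigned to a node of $D_{p_i}$. So assignments for the two groups never conflict, and the claim follows.

Let $\mathrm{next}(i)$ be the smallest $j>i$ such that $p_j$ is relevant and $X_{i,j}$ fits in $D_{p_j}$, if such a $j$ exists. All values of $\mathrm{next}$ come from $O(k^2)$ independent matching problems, so they can be computed in $\NC$ by Fact~\ref{fact:nc}. By the claim, the clients on the path have indices $\mathrm{next}(0),\mathrm{next}(\mathrm{next}(0)),\dots$. We list them by pointer jumping.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:nc}(b).}
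Compute $D$ by Fact~\ref{fact:nc} and the clients by Lemma~\ref{lem:u-nc}. One more matching decides whether the clients fit in $V$. If they do, Lemma~\ref{lem:u-sound} gives a tree with degrees at most $b(v)+1$. If they do not, then $b$ is infeasible by Lemma~\ref{lem:u-complete}. We try all uniform bounds in parallel, as in Appendix~\ref{app:unknown}. \qed

\appendix

\section{Searching for the Degree Bound}\label{app:unknown}

Each of our algorithms succeeds on the uniform bounds $b\equiv k$ whenever $k\ge\Dst$. It may also succeed for smaller $k$, and in that case its output still satisfies the guarantee for $k$.

Sequentially, we maintain integers $k_0<k_1$, starting from $k_0=0$ and $k_1=n$. The algorithm succeeds on $k_1$, and it fails on $k_0$ unless $k_0=0$. Thus $k_0<\Dst$ throughout. After $O(\log n)$ bisection steps we have $k_1=k_0+1\le\Dst$, and we return the tree found for $k_1$.

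In parallel, we try all $k\in\{1,\dots,n\}$ at once and keep the smallest value that succeeds.

\section{Bipartite Matching Is Necessary}\label{app:matching}

Fix an integer constant $a\ge0$. We show that an $\NC$ algorithm with additive error $a$ decides bipartite perfect matching in $\NC$. It suffices to treat undirected graphs, since a directed algorithm gives an undirected one with error $a+1$.

Take a bipartite graph with sides $A$ and $B$, each of size $n\ge2$, and with no isolated node. Replace each node of $A$ by $p=(a+3)n$ copies with the same neighbors, and add a path through all of $B$.

If there is a perfect matching, then attaching each copy to its partner gives $\Dst\le p+2$. Otherwise, some set $X\subseteq A$ has at most $|X|-1$ neighbors. In any spanning tree, each of the $p|X|$ copies has an edge to one of these neighbors. Hence
\[
\Dst\;\ge\;\frac{p|X|}{|X|-1}\;\ge\;p+\frac{p}{n-1}\;>\;p+a+2 .
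\]
So the returned tree has maximum degree at most $p+a+2$ exactly when a perfect matching exists.

\end{document}
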